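\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\bc}{{\mathbb C}}
\newcommand{\bh}{{\mathbb H}}
\newcommand{\br}{{\mathbb R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bs}{\backslash}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newenvironment{pf}{\begin{trivlist}\item[]{\bf Proof:\ }}
{\mbox{}\hfill\rule{.08in}{.08in}\end{trivlist}}

\begin{document}
\title[Rigidity of large limit sets]
{Rigidity of large limit sets in quaternionic hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n$ large, a convex cocompact subgroup of $Sp(n,1)$
which is the fundamental group of a closed aspherical $(4n-4)$-manifold
stabilizes a quaternionic hyperplane. Moreover, every convex cocompact
subgroup whose limit set has Hausdorff dimension at least $4n-2$ is a
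lattice or contains a lattice of $Sp(1)\times Sp(n-1,1)$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Groups of codimension 4}

A torsion free uniform lattice of $Sp(n-1,1)$ acts on $H^n_\bh$, and the
quotient is an $\br^4$-bundle over a closed manifold. How rigid is this
picture? For $n=2$, I. Kim and P. Pansu \cite{KP} showed that small
deformations keep an invariant quaternionic line, and they expect the same
of all discrete faithful representations. For $n\geq 3$, K. Corlette's
superrigidity theorem \cite{C2} controls the representations of these
lattices. It does not tell whether other closed manifolds can serve as the
base. We show that in high dimensions they cannot.

\begin{thm}\label{manifold}
Let $n\geq 1000$. Let $\Gamma\subset Sp(n,1)$ be a convex cocompact subgroup
which is virtually a Poincar\'e duality group of dimension $4n-4$. Then
$\Gamma$ stabilizes a quaternionic hyperplane and acts cocompactly on it.
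\end{thm}

This applies to fundamental groups of closed aspherical $(4n-4)$-manifolds
and, by \cite{BM}, to groups whose limit set is a topological
$(4n-5)$-sphere. There is no such theorem for real hyperbolic hyperplanes,
because of bending \cite{JM}.

The bound on $n$ has not been optimized, but our method does not reach
$n=2$. The problems raised in \cite{KP} about discrete faithful
representations and about a quaternionic Toledo invariant are not settled
here.

\subsection{Groups with large limit sets}

Let the curvature of $H^n_\bh$ range in $[-4,-1]$, and let $\delta(\Gamma)$
denote the critical exponent. For convex cocompact $\Gamma$, this is the
Hausdorff dimension of the limit set in the Carnot metric. Corlette's gap
theorem \cite{C1} states that $\delta(\Gamma)\leq 4n$ unless $\Gamma$ is a
lattice. Lattices of a hyperplane have $\delta=4n-2$, and Corlette gave
examples of infinite covolume with $\delta>4n-2$. These are Zariski dense,
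see \cite{Sk}. It turns out that a large limit set always has a hyperplane
behind it.

\begin{thm}\label{large}
Let $n\geq 1000$. Let $\Gamma\subset Sp(n,1)$ be a convex cocompact subgroup
which is not a lattice. The following are equivalent.
\begin{enumerate}
\item $\delta(\Gamma)\geq 4n-2$.
\item $\Gamma$ contains a uniform lattice of a conjugate of
$Sp(1)\times Sp(n-1,1)$.
\end{enumerate}
Both hold if $H_{4n-4}(\Gamma,\br)\neq 0$.
\end{thm}

Thus an inequality on orbit growth produces a compact totally geodesic
submanifold, and an infinite subgroup with property (T). In particular,
convex cocompact groups with the Haagerup property have $\delta<4n-2$.

\textbf{Question}. Does Theorem \ref{large} extend to all discrete subgroups,
if non uniform lattices are allowed in (2)?

\subsection{Groups of higher codimension}

A lattice of a quaternionic subspace of real dimension $d$ has $\delta=d+2$.

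\begin{thm}\label{higher}
Let $1\leq p\leq 2\sqrt n-4$ and $d=4n-p$. Let $\Gamma\subset Sp(n,1)$ be a
convex cocompact subgroup such that
$$H_d(\Gamma,\br)\neq 0\quad\text{and}\quad\delta(\Gamma)\leq d+\tfrac52 .$$
Then $d$ is divisible by $4$, and a subgroup of $\Gamma$ acts cocompactly on
a quaternionic subspace of real dimension $d$. If $\Gamma$ is a Poincar\'e
duality group of dimension $d$, it stabilizes this subspace.
\end{thm}

Inequalities between homological degrees and critical exponents have been
obtained by G. Carron and E. Pedon \cite{CP}, M. Kapovich \cite{Ka}, and
C. Connell, B. Farb and D. B. McReynolds \cite{CFM}. The rigidity theorems
which go with such inequalities, from R. Bowen's \cite{Bo} to \cite{Ka,Ca},
concern the case of equality. In Theorems \ref{large} and \ref{higher}, no
equality is assumed.

\textbf{Question}. Can the assumption on $\delta$ be removed for Poincar\'e
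duality groups when $p>4$?

\subsection{Plan of the paper}

The group $Sp(n,1)$ has an infinite family of isolated unitary
representations. Section \ref{gap} turns their isolation into a spectral gap.
In section \ref{doubling}, we show that if $\delta(\Gamma)$ is not too large
and one of them occurs in $L^2(\Gamma\bs Sp(n,1))$, then infinitely many do.
The tool is the nonlinear map $f\mapsto f^2/|f|$. (Products of automorphic
forms are played against the unitary dual, for another purpose, in
\cite{KMP}.) In section \ref{limit}, this sequence yields an invariant
measure, to which Ratner's theorem applies. The scheme of that step is
borrowed from quantum ergodicity, see \cite{SV,NV}. Theorem \ref{higher} is
proved in section \ref{homology}. Section \ref{ground} contains two estimates
on the first eigenfunction, from which Theorems \ref{manifold} and
\ref{large} follow in section \ref{end}.

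\section{A spectral gap}\label{gap}

\subsection{Preliminaries}

Let $G=Sp(n,1)$, $K=Sp(n)\times Sp(1)$, $\mathfrak g=\mathfrak k\oplus\fp$ and
$Q=4n+2$. The positive coordinates of $\bh^{n,1}$ are numbered $1,\dots,n$ and
the negative one $0$. The roots of a maximal torus of $K$ in $\fp_\bc$ are
$\pm e_i\pm e_0$. We write $K$-types as $(\mu;s)$, where $\mu$ is a partition,
of size $|\mu|$ and with $\ell(\mu)$ rows, and $s\geq0$ is an integer. Casimir
operators are taken with respect to the invariant form which induces the
metric. That of $K$ equals $2c_n(\mu)+2c_1(s)$ on $(\mu;s)$, where
$$c_n(\mu)=\sum_i\mu_i(\mu_i+2n+2-2i).$$
Let $a_t=\exp(tH_0)$ be a unit speed translation in coordinates $n$ and $0$.
Its centralizer in $K$ is $M=Sp(n-1)\times Sp(1)$.

By Selberg's lemma and transfer, it suffices to prove the theorems for torsion
free groups. So $\Gamma$ will be torsion free, non elementary, convex
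cocompact and not a lattice. We put
$$X=\Gamma\bs H^n_\bh,\qquad \kappa=Q-\delta(\Gamma).$$
By \cite[Theorems 4.2 and 4.4]{C1}, $\kappa\geq2$, and the bottom of the
spectrum of $X$ is $\kappa(Q-\kappa)$ if $\kappa\leq Q/2$, and $Q^2/4$
otherwise.

Fix an integer $r\geq1$ with $n\geq(r+2)^2$. Let $U(r)\subset Sp(r)$ act on the
first $r$ coordinates, and $L=Sp(n-r,1)$ on the others. Put $K_L=K\cap L$ and
$\fp_L=\fp\cap\mathfrak l$. Say that a vector $f$ in a unitary representation
of $G$ has {\em charge} $j$ if it is fixed by $K_L$ and transforms under $U(r)$
by $\det^j$. The {\em energy} of a $K_L$-fixed vector is
$$E(f)=\sum_Y\|Yf\|^2\in[0,\infty],$$
where $Y$ runs over an orthonormal basis of $\fp_L$. Finally, let
$$e(x)=x(Q-4r-x).$$
This function increases on $[0,Q/2-2r]$, and $2r+2<Q/2-2r$.

\begin{lemma}\label{decay}
Let $0<x\leq2r+2$. In a unitary representation of $G$, let $\mathcal V$ be the
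space of vectors of charge $j$, or the space of all $K_L$-fixed vectors. Then
$E(f)\geq e(x)\|f\|^2$ on $\mathcal V$ if and only if
$\ip{a_tf}{f}=O(e^{-xt})$, as $t\to+\infty$, for all $K$-finite
$f\in\mathcal V$.
\end{lemma}

\begin{pf}
We have $\ip{a_tf}{f}=\int\phi_\theta(t)\,dm_f(\theta)$, where $m_f$ is the
spectral measure of $f$ for the form $E$, and $\phi_\theta$ is the spherical
function of $L$ with eigenvalue $\theta$. For $0\leq y<Q/2-2r$, the function
$\phi_{e(y)}$ is positive, comparable to $e^{-yt}$, and dominates
$|\phi_\theta|$ for $\theta\geq e(y)$. So the decay holds exactly when $m_f$ is
carried by $[e(x),\infty)$. This condition defines a closed subspace, and
$K$-finite vectors are dense in $\mathcal V$.
\end{pf}

\begin{lemma}\label{domination}
Let $0<x\leq2r+2$, and let $\Gamma'\subset G$ be discrete and torsion free, with
$\delta(\Gamma')\leq Q-x$. Then $K$-finite matrix coefficients of
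$L^2(\Gamma'\bs G)$ are $O(e^{-xt})$, and $E(f)\geq e(x)\|f\|^2$ for all
$K_L$-fixed $f$.
\end{lemma}

\begin{pf}
A $K$-finite function is pointwise dominated by a $K$-invariant $L^2$ function
$F$. The spectrum of $\Gamma'\bs H^n_\bh$ lies in $[x(Q-x),\infty)$, so the
previous proof, with $G$ in place of $L$, gives $\ip{a_tF}{F}=O(e^{-xt})$. Now
apply Lemma \ref{decay}.
\end{pf}

\subsection{Baldoni Silva's theorem}

Let $\sigma=(\lambda;s)$ be an irreducible representation of $M$. Let
$I(\lambda,s,x)$ be the space of $K$-finite functions $F:G\to V_\sigma$ such
that
$$F(gma_tu)=e^{-(Q-x)t}\sigma(m)^{-1}F(g)\qquad(m\in M,\ u\in N).$$
For $x<Q/2$, it has a unique irreducible quotient $J(\lambda,s,x)$. This
quotient contains the minimal $K$-types of $I(\lambda,s,x)$, and has a
$K$-finite coefficient asymptotic to $e^{-xt}$. Every non tempered irreducible
unitary representation is some $J(\lambda,s,x)$ with $0\leq x<Q/2$. See
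\cite{Kn} for these facts.

The next statement is part of M. W. Baldoni Silva's classification \cite{BS}.
As the exact constants matter, we include a proof by the method of \cite{BOO}.

\begin{thm}\label{dual}
Assume that $J=J(\lambda,s,x)$ is unitary and $2\ell+s\leq2n-4$, where
$\ell=\ell(\lambda)$. Then $J$ contains the $K$-type $(\lambda;s)$, and
\begin{itemize}
\item either $x\geq2\ell+s+2$,
\item or $s=0$, $x=2\ell$, and $J$ does not contain $(\lambda+e_{\ell+1};1)$.
\end{itemize}
\end{thm}

In the second case we call $J$ {\em isolated} and denote it by $\pi_\lambda$.

\begin{pf}
By the branching rule, a $K$-type $(\mu;s')$ of $I=I(\lambda,s,x)$ satisfies
$\mu\supset\lambda$, $\ell(\mu)\leq\ell+2$ and $s'\geq s-|\mu|+|\lambda|$. Each
box added to $\lambda$ increases $\|(\mu;s')+2\rho_K\|^2$ by at least
$4(n-\ell)-3$. Each unit removed from $s$ decreases it by at most $2s+3$, which
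is less. So $\tau_0=(\lambda;s)$ is minimal, and occurs in $J$.

Choose an orthonormal basis $Y_i$ of $H_0^\perp\subset\fp$ and
$S_i\in\mathfrak k$ such that $S_i+Y_i$ is an eigenvector of
$\mathrm{ad}\,H_0$, with eigenvalue $j_i\in\{1,2\}$. Restrict functions to $K$,
and let $T=-\sum j_i^{-1}S_i^2$ act by right derivatives. For $Y\in\fp$, put
$\omega_Y(k)=\ip{Y}{\mathrm{Ad}(k)H_0}$. Then
$S_i\omega_Y=-j_i\ip{Y}{\mathrm{Ad}(k)Y_i}$ and $T\omega_Y=Q\omega_Y$. Hence $Y$
acts on $I$ by
$$(Q-x)\omega_Y+\sum_i\ip{Y}{\mathrm{Ad}(k)Y_i}S_i
=(Q/2-x)\omega_Y+\tfrac12[T,\omega_Y].$$

Consider also $\tau_1=(\lambda+e_{\ell+1};|s-1|)$ and, if $s=0$,
$\tau_2=(\lambda+e_{\ell+1}+e_{\ell+2};0)$. Restrict the $Sp(n)$ factors of
$\tau_0,\tau_1,\tau_2$ to $Sp(n-1)\times Sp(1)$. The multiplicity space of
$\lambda$ is then irreducible, of highest weight $s''=0,1,0$ respectively. So
each $\tau_i$ occurs once in $I$. In terms of Casimir operators,
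$T=\Omega_K-\frac12\Omega_{M_1}-\frac12\Omega_M$ with
$M_1=Sp(n-1)\times Sp(1)^2$. Its value on $\tau_i=(\mu;s')$ is thus
$2c_n(\mu)+c_1(s')-c_1(s'')$ plus a constant. From $\tau_i$ to $\tau_{i+1}$, it
increases by $Q-2u_i$, where
$$u_0=2\ell+s+2\ \text{ if }s\geq1,\qquad
u_0=2\ell,\ u_1=2\ell+2\ \text{ if }s=0.$$

Multiplication by the $\omega_Y$ links $\tau_i$ to $\tau_{i+1}$ nontrivially.
Indeed, the products of $\tau_0$ with one or two such functions are the matrix
coefficients of $K$ against $H_0\otimes V_\sigma$ or
$H_0\otimes H_0\otimes V_\sigma$. The highest weight vector $v$ of $\lambda$ is
fixed by $Sp(n-\ell)$. Under $Sp(n-\ell)\times Sp(1)$, the vector $H_0$
generates $\bc^{2(n-\ell)}\otimes\bc^2$, and $H_0\otimes H_0$ generates a module
containing the traceless part of $\wedge^2\bc^{2(n-\ell)}$. So we reach
$w_{\ell+1}\otimes v$ and $(w_{\ell+1}\wedge w_{\ell+2})\otimes v$, where $w_i$
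has weight $e_i$. These have nonzero components of highest weights
$\lambda+e_{\ell+1}$ and $\lambda+e_{\ell+1}+e_{\ell+2}$. Moreover $\tau_1$ is
the only possible intermediate step from $\tau_0$ to $\tau_2$.

The scalar product of $J$ pulls back to $\alpha_i$ times that of $L^2(K)$ on
$\tau_i$, with $\alpha_0>0$ and $\alpha_i\geq0$. Its invariance now reads
$$\alpha_{i+1}(Q-x-u_i)=\alpha_i(x-u_i).$$
Since $Q-x-u_i>0$, the theorem follows.
\end{pf}

\subsection{Decay of charged vectors}

\begin{lemma}\label{taylor}
Let $f$ be a $K$-finite vector of charge $j\geq1$ in a unitary
$J(\lambda,s,x)$. Let $z\leq2r+2$, and assume that $\ip{a_tf}{f}$ is not
$O(e^{-zt})$. Then $2\ell(\lambda)+s\leq2n-4$, and there is an integer $k$ such
that
$$x+k<z,\qquad k\equiv s \bmod 2,\qquad
k\geq\sum_{i\leq r}\max(j-\lambda_i,0).$$
If $s=0$ and $x=2r$, then $e^{2rt}\ip{a_tf}{f}$ has a nonzero limit.
\end{lemma}

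\begin{pf}
Lift $f$ to $F\in I(\lambda,s,x)$. The linear form $\ip{\cdot}{f}$ is given by
some $h\in I(\lambda,s,Q-x)$. Writing the pairing as an integral over the
opposite group $\bar N$ and changing variables, we get
$$\ip{a_tf}{f}=e^{-xt}\int_{\bar N}\ip{F(u)}{h(a_tua_{-t})}\,du .$$
Let $|u|$ be a homogeneous norm, so that $|a_tua_{-t}|=e^{-t}|u|$. On $\bar N$,
the function $h$ is smooth and bounded, and $|F(u)|\leq C(1+|u|^2)^{x-Q}$. Let
$k\leq\infty$ be the homogeneous order of vanishing of $h$ at $1$. For real
$k'\in[0,k]$ we have $|h(u)|\leq C|u|^{k'}$, so the coefficient is
$O(e^{-(x+k')t})$ provided $k'<Q-2x$. Trying $k'=0$ and then $k'=z-x$, we find
that $x+k<z$. In particular $k\leq2r+1$.

The Taylor term of degree $k$ of $h$ is fixed by $Sp(n-r-1)\times Sp(1)\subset M$
and transforms by $\det^j$ under $U(r)$. So there is a nonzero vector of this
kind in one of the $M$-modules
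$$V_\sigma\otimes(\bc^{2n-2}\otimes\bc^2)^{\otimes k_1}\otimes
(S^2\bc^2)^{\otimes k_2},\qquad k_1+2k_2=k.$$
Invariance under $Sp(1)$ gives $s\leq k$ and $s\equiv k\bmod2$. Each step of the
branching rule removes at most two rows, so invariance under $Sp(n-r-1)$ gives
$\ell(\lambda)\leq2r+k$. Hence $2\ell(\lambda)+s\leq10r+3\leq2n-4$.

As an $Sp(n-1)$-module, our tensor product embeds in a sum of Schur functors
$S_\nu(\bc^{2n-2})$ with $\nu\supset\lambda$ and $|\nu|=|\lambda|+k_1$. Under
$U(r)$, such a functor is a sum of modules
$S_\alpha(\bc^r)\otimes S_\beta(\bc^r)^*$ with $\alpha\subset\nu$. These contain
$\det^j$ only if $\alpha_i=\beta_i+j$ for all $i\leq r$. So $\nu_r\geq j$, which
gives the lower bound on $k$.

If $s=0$, the Taylor term of degree $1$ vanishes by parity, and
$|h(u)-h(1)|\leq C|u|^2$. For $x=2r$, the coefficient is therefore
$ce^{-2rt}+O(e^{-(2r+2)t})$, and $c\neq0$ by assumption.
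\end{pf}

Let $E_j$ be the infimum of the energies of unit vectors of charge $j$ in
$L^2(\Gamma\bs G)$.

\begin{Prop}\label{jump}
Assume that $\kappa>2r-2$, and that
\begin{enumerate}
\item either $j\geq2$ and $E_j<e(2r+2)$,
\item or $j=1$, $r=2$, $\kappa\leq4$ and $E_1<e(\kappa+2)$.
\end{enumerate}
Then $E_j\leq e(2r)$, and $L^2(\Gamma\bs G)$ contains an isolated representation
$\pi_\lambda$ with $\ell(\lambda)=r$ and $\lambda_r\geq j$.
\end{Prop}

\begin{pf}
Let $z=2r+2$ in case (1) and $z=\kappa+2$ in case (2). Write
$L^2(\Gamma\bs G)$ as a direct integral of irreducible representations. Those
which have a unit vector of charge $j$ and energy $<e(z)$ form a set of positive
measure. By Lemma \ref{decay}, each of them has a $K$-finite vector $f$ of
charge $j$ whose coefficient is not $O(e^{-zt})$. So it is not tempered, and
Lemma \ref{taylor} and Theorem \ref{dual} apply.

Suppose that it is not isolated. Then
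$$2\ell+s+2+k\leq x+k<z,\qquad k\geq j\max(r-\ell,0).$$
This is impossible in case (1). In case (2), $2\ell+s+2+k$ is even and less than
$6$, which forces $\ell=s=0$ and $k=2$. The representation is then spherical,
with $x<\kappa$. Such representations lie below the spectrum of $X$, so they
form a null set.

Isolated representations are countable, so one from our set, say $\pi_\lambda$,
is a subrepresentation. Lemma \ref{domination} gives $2\ell>2r-2$. As
$2\ell+k<2r+2$ and $k$ is even, we get $\ell=r$ and $k=0$, whence
$\lambda_r\geq j$. By Lemma \ref{taylor}, the coefficient of $f$ is not
$O(e^{-yt})$ for any $y>2r$. Lemma \ref{decay} yields $E_j\leq e(2r)$.
\end{pf}

\section{Doubling the charge}\label{doubling}

\begin{Prop}\label{many}
Assume that $\kappa\geq2r-\frac12$ and that $E_j\leq e(2r)$ for some $j\geq1$.
Then $L^2(\Gamma\bs G)$ contains isolated representations $\pi_\lambda$ with
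$\ell(\lambda)=r$ and $\lambda_r$ arbitrarily large.
\end{Prop}

\begin{pf}
Let $f$ be a function on $\Gamma\bs G$ of charge $j$, norm $1$ and finite energy.
Then $f^2/|f|$, extended by $0$ where $f$ vanishes, has charge $2j$ and norm
$1$. The map $\zeta\mapsto\zeta^2/|\zeta|$ is Lipschitz on $\bc$, preserves the
modulus and doubles the argument. By the chain rule,
$$E(f^2/|f|)=4E(f)-3E(|f|).$$
Lemma \ref{domination} gives $E(|f|)\geq e(2r-\frac12)$. Therefore, with
$D=Q-8r\geq10$,
$$E_{2j}-e(2r)\leq3\big(e(2r)-e(2r-\tfrac12)\big)=\tfrac32D+\tfrac34<2D-4.$$
The right hand side equals $e(2r+2)-e(2r)$. So Proposition \ref{jump} applies to
$2j$, and brings the bound back to $E_{2j}\leq e(2r)$. We can thus repeat the
operation indefinitely.
\end{pf}

\section{From representations to totally geodesic subspaces}\label{limit}

Call a quaternionic subspace $\Sigma\subset H^n_\bh$ {\em periodic} if its
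stabilizer $\Gamma_\Sigma$ in $\Gamma$ acts cocompactly on it. This section
proves the following criterion.

\begin{thm}\label{criterion}
Assume that $\kappa\geq2r-\frac12$ and that $E_j\leq e(2r)$ for some $j\geq1$.
Then there is a periodic quaternionic subspace of real codimension $2r$.
\end{thm}

\subsection{Highest weight vectors}

\begin{lemma}\label{energy}
Let $\ell(\lambda)=r$. Let $f$ be a unit highest weight vector of type
$(\lambda;0)$, in an irreducible unitary representation where the Casimir
operator equals $2c_{n-1}(\lambda)-2r(Q-2r)$, for instance in $\pi_\lambda$.
Then $f$ is fixed by $K_L$, and
$$E(f)\leq2r(Q-2r)<e(2r+2).$$
\end{lemma}

\begin{pf}
The vector $f$ is fixed by $K_L$ because $\lambda_i=0$ for $i>r$. Let $Z_\beta$
be unit root vectors in $\fp_\bc$. The difference of the Casimir operators of
$K$ and $G$ gives
$$\sum_\beta\|Z_\beta f\|^2=4|\lambda|+2r(Q-2r).$$
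For $\beta=e_a\pm e_0$, the commutation relations give
$\|Z_\beta f\|^2-\|Z_{-\beta}f\|^2=2\lambda_a$. So the roots $\pm e_a\pm e_0$
with $a\leq r$ contribute at least $4|\lambda|$. The others contribute $E(f)$.
Finally, $e(2r+2)-2r(Q-2r)=8(n-r^2-2r)>0$.
\end{pf}

\begin{lemma}\label{almost}
Let $f$ be as above, in $\pi_\lambda\subset L^2(\Gamma\bs G)$. Let $\psi$ be a
bounded real measurable function on $\Gamma\bs G$, which is $C^1$ and
$1$-Lipschitz along almost every $K$-orbit. Then, for unit $Y\in\fp_L$,
$$\Big|\int\psi\;Y|f|^2\Big|\leq C(n)\,\lambda_r^{-1/2}.$$
\end{lemma}

\begin{pf}
The integral is $2\,\mathrm{Re}\ip{Yf}{\psi f}$. The $K_L$-conjugates of
$Z=Z_{e_{r+1}+e_0}$ span $\fp_L\otimes\bc$, and $K_L$ fixes $f$. So it suffices
to bound $\ip{Zf}{\psi f}$.

For weight reasons, $Zf$ can only have components of type $(\lambda+e_i;1)$ with
$i\leq r+1$. By Theorem \ref{dual}, the type $i=r+1$ is missing. Write
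$Zf=y_1+\dots+y_r$ accordingly.

Let $\xi_{ab}$ be the standard basis of
$\mathfrak{gl}(r+1)\subset\mathfrak{sp}(n)_\bc$, and
$B=\sum_{a\leq r}\xi_{r+1,a}\xi_{a,r+1}$. The elements
$C_m=\sum_{a,b\leq m}\xi_{ab}\xi_{ba}$ satisfy
$$C_{r+1}=C_r+\xi_{r+1,r+1}^2+2B+\sum_{a\leq r}(\xi_{aa}-\xi_{r+1,r+1}).$$
Since $Z$ commutes with $\mathfrak{gl}(r)$, each $y_i$ is a highest weight vector
of weight $\lambda$ for $\mathfrak{gl}(r)$. Its weight differs from
$\lambda+e_i$ by a root of $\mathfrak{gl}(r+1)$, so it lies in a
$\mathfrak{gl}(r+1)$-module of highest weight $\lambda+e_i$. As $C_m$ equals
$\sum\mu_a(\mu_a+m+1-2a)$ on the module of highest weight $\mu$, we obtain
$$By_i=(\lambda_i+r+1-i)\,y_i .$$
Thus $Zf=By$, for a vector $y$ such that
$$\sum_a\|\xi_{a,r+1}y\|^2=\ip{By}{y}\leq\|Zf\|^2/\lambda_r\leq E(f)/\lambda_r .$$
Since $\xi_{a,r+1}f=0$, integration by parts along $K$ gives
$$\ip{Zf}{\psi f}=\sum_a\ip{\xi_{a,r+1}y}{(\xi_{a,r+1}\psi)f}.$$
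We conclude with Lemma \ref{energy}.
\end{pf}

\subsection{An invariant measure}

Under the assumptions of Theorem \ref{criterion}, Proposition \ref{many} provides
a sequence $f_i$ of such vectors with $\lambda_r\to\infty$.

\begin{lemma}\label{measure}
A subsequence of the measures $|f_i|^2dg$ converges weakly to an $L$-invariant
probability measure $\mu$ with compact support.
\end{lemma}

\begin{pf}
Let $\rho$ be the distance to the convex core, viewed as a function on
$\Gamma\bs G$. It is proper, $1$-Lipschitz, and convex on $X$. Outside the core,
its Hessian is at least $\tanh\rho$ on the orthogonal of its gradient. The
$L$-orbits project to totally geodesic subspaces. So the distribution
$\sum Y^2\rho$, summed over an orthonormal basis of $\fp_L$, is nonnegative, and
is at least $1$ where $\rho>1$. As $|f_i|^2$ and its derivatives are integrable,
$$\int_{\{\rho>1\}}|f_i|^2\leq-\sum_Y\int(Y\rho)\,Y|f_i|^2 .$$
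Along almost every $K$-orbit, $Y\rho$ is a fixed covector of norm at most $1$
evaluated on $\mathrm{Ad}(k)Y$. So the right hand side tends to $0$ by Lemma
\ref{almost}, and a subsequence converges to a probability measure $\mu$ on
$\{\rho\leq1\}$. The same lemma gives $\int Y\psi\,d\mu=0$ for all
$\psi\in C_c^\infty$ and $Y\in\fp_L$. Since $\exp\fp_L$ generates $L$, the
measure $\mu$ is $L$-invariant.
\end{pf}

\subsection{Proof of Theorem \ref{criterion}}

We use M. Ratner's theorem \cite{Ra}, which is valid for any discrete subgroup.
Since $L$ is generated by unipotent one-parameter subgroups, every ergodic
$L$-invariant probability measure on $\Gamma\bs G$ is the invariant measure on a
closed orbit $\Gamma gH$ of a closed connected subgroup $H\supset L$. For almost
all ergodic components of $\mu$, this orbit is compact.

As an $L$-module, $\mathfrak g=\mathfrak l\oplus\mathfrak{sp}(r)\oplus
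\mathrm{Hom}_\bh(\bh^r,\bh^{n-r,1})$. Hence
$\mathfrak h=\mathfrak l\oplus\mathfrak c\oplus\mathrm{Hom}_\bh(W,\bh^{n-r,1})$,
where $W\subset\bh^r$ is a quaternionic subspace preserved by $\mathfrak c$. So
$H$ acts transitively on a quaternionic subspace containing $H^{n-r}_\bh$. This
shows that for $\mu$-almost every $\Gamma g$, the subspace $gH^{n-r}_\bh$ lies in
a periodic subspace.

These periodic subspaces are countable, being determined by their finitely
generated stabilizers. Their $\Gamma$-orbits are locally finite, so a nonempty
intersection of two of them is periodic. Thus there is a smallest periodic
subspace $\Sigma(g)$ containing $gH^{n-r}_\bh$. Choose representatives
$\Sigma_1,\Sigma_2,\dots$ of the $\Gamma$-orbits of the $\Sigma(g)$. The covering
$$\Omega=\coprod_k\Gamma_{\Sigma_k}\bs G\longrightarrow\Gamma\bs G$$
has an $L$-equivariant Borel section $\varsigma$ over an invariant set of full
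measure: represent a point by $g$ such that $\Sigma(g)=\Sigma_k$, and send it to
$\Gamma_{\Sigma_k}g$.

Since $Q-\mathrm{codim}\,\Sigma_k=\delta(\Gamma_{\Sigma_k})\leq\delta(\Gamma)$,
every $\Sigma_k$ has codimension at least $2r$. Suppose that none has
codimension $2r$. Then all have codimension at least $2r+2$, and Lemma
\ref{domination} gives
\begin{equation}\label{cover}
E(F)\geq e(2r+2)\|F\|^2\quad\text{for all $K_L$-fixed }F\in L^2(\Omega).
\end{equation}

We lift most of $f_i$ to $\Omega$. Fix a smooth $K_L$-biinvariant probability
density $\vartheta$ on $L$, with compact support $A=A^{-1}$. Let $\eta>0$. By
Lusin's theorem, $\varsigma$ is continuous on a compact set $C$ with
$\mu(C)>1-\eta^2$. The covering is injective on the compact set
$\varsigma(C)A=\varsigma(CA)$. So it is injective on $UA$, for some open
neighborhood $U$ of $\varsigma(C)$. Take a continuous $\chi_0$ with values in
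$[0,1]$, equal to $1$ on $C$ and compactly supported in the image of $U$. Put
$$\chi(w)=\int_L\chi_0(wl)\vartheta(l)\,dl .$$
This function is $K_L$-invariant. It is continuous and compactly supported, and
so are the $Y\chi$ for unit $Y\in\fp_L$. As $\mu$ is $L$-invariant, $1-\chi$ and
$Y\chi$ have norm $O(\eta)$ in $L^2(\mu)$, with constants depending only on
$\vartheta$.

The function $\chi f_i$ lifts to $UA$ with the same norm and energy. By
(\ref{cover}),
$$\sqrt{e(2r+2)}\,\|\chi f_i\|\leq\sqrt{E(f_i)}
+\Big(\sum_Y\|(Y\chi)f_i\|^2\Big)^{1/2}.$$
Letting $i\to\infty$ and then $\eta\to0$, we contradict Lemma \ref{energy}. This
proves Theorem \ref{criterion}.

\section{Proof of Theorem \ref{higher}}\label{homology}

The assumption on $\delta$ reads $\kappa\geq p-\frac12$. We first produce an
$L^2$ harmonic $p$-form (compare \cite{MP}). By Poincar\'e duality, there are a
closed $d$-form $\alpha$ and a compactly supported closed $p$-form $\beta$ on $X$
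with $\int\alpha\wedge\beta\neq0$. Pull $\alpha$ back by the nearest point
retraction onto a metric neighborhood of the convex core which contains the
support of $\beta$. We get a weakly closed form of size $O(e^{-d\rho})$. It is
square integrable, since volume grows like $e^{Q\rho}$ and $2d>Q$. It pairs
nontrivially with $\beta$, so $\beta$ is not an $L^2$ limit of differentials of
compactly supported forms. Hence the harmonic part of $\beta$ is nonzero.

By Kuga's lemma \cite{BW}, $L^2(\Gamma\bs G)$ then contains one of the finitely
many irreducible unitary representations $\pi$ with
$H^p(\mathfrak g,K;\pi)\neq0$. According to D. Vogan and G. Zuckerman \cite{VZ},
$\pi$ is attached to the parabolic subalgebra
$\mathfrak l'\oplus\mathfrak u$ defined by a dominant element
$(x_1,\dots,x_n;x_0)$ of the compact Cartan subalgebra. It has Casimir
eigenvalue $0$. It contains the $K$-type whose highest weight is the sum of the
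roots of $\mathfrak u\cap\fp_\bc$. Its cohomology is that of the compact dual of
the symmetric space of $\mathfrak l'$, shifted by
$\dim\mathfrak u\cap\fp_\bc$.

If $x_0>0$, the shift is at least $n>p$. So $x_0=0$. Let $r$ be the number of
nonzero $x_i$. Then the shift is $2r$ and the compact dual is $\bh P^{n-r}$, so
that
$$p\in\{2r,\,2r+4,\,2r+8,\dots\}.$$
As $X$ has infinite volume, $\pi$ is nontrivial and $r\geq1$. Also
$n\geq(r+2)^2$.

The distinguished $K$-type is $(\lambda;0)$ with $\lambda=2(e_1+\dots+e_r)$. Its
highest weight vector has charge $2$, and $2c_{n-1}(\lambda)=2r(Q-2r)$. So Lemma
\ref{energy} gives $E_2<e(2r+2)$. By Lemma \ref{domination}, $\kappa<2r+2$.
Together with $\kappa\geq p-\frac12$, this forces $p=2r$. Now Proposition
\ref{jump} gives $E_2\leq e(2r)$, and Theorem \ref{criterion} gives a periodic
quaternionic subspace $\Sigma$ of real dimension $d$.

If $\Gamma$ is a Poincar\'e duality group of dimension $d$, its subgroups of
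infinite index have cohomological dimension less than $d$, by \cite{St}. So
$\Gamma_\Sigma$ has finite index. Then $\Sigma$ is the convex hull of the limit
set, and it is invariant under $\Gamma$ and under any group containing $\Gamma$
with finite index. This completes the proof.

\section{The first eigenfunction}\label{ground}

In this section, $n\geq1000$, $r=2$ and $\kappa\leq4$. We check the two
assumptions of Theorem \ref{criterion}.

\subsection{Divergence identities}

Let $\Phi>0$ be the Poisson transform of the Patterson--Sullivan measure. It is
an eigenfunction on $X$, of size $O(e^{-\delta\rho})$, hence square integrable.
Normalize it so that $d\nu=\Phi^2d\mathrm{vol}$ is a probability measure. Since
$\Phi$ is a positive superposition of exponentials of Busemann functions, all
derivatives of $\log\Phi$ are bounded.

Rescale the metric so that $\mathrm{Ric}=-1$. The curvature then ranges in
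$[-4\ep,-\ep]$ with $\ep=1/(4n+8)$. The eigenvalue of $\Phi$, which is the bottom
of the spectrum, becomes $\Lambda=\ep\kappa\delta\in[1,\kappa]$. Put
$$m=\nabla\log\Phi,\qquad q=|m|^2,\qquad P=-\nabla m .$$
Let $J_1,J_2,J_3$ be a local frame of the quaternionic structure. The following
do not depend on its choice:
\begin{gather*}
S=P+\sum_kJ_k^{-1}PJ_k,\qquad\varphi=\sum_kP(J_km,J_km),\\
W=\varphi\,m-\sum_kP(m,J_km)J_km .
\end{gather*}
Write $\mathcal DV=\mathrm{div}\,V+2\ip{m}{V}$. As $X$ is complete,
$\int\mathcal DV\,d\nu=0$ whenever $V$ and $\nabla V$ are bounded.

\begin{lemma}\label{identities}
We have $\nabla q=-2Pm$, and
\begin{align*}
\mathcal Dm&=q-\Lambda,\\
\mathcal D(Pm)&=q-|P|^2,\\
\mathcal D(Sm)&=(24\ep-2)q+2\varphi-\tfrac14|S|^2,\\
\mathcal DW&=\varphi(q-\Lambda)
+\sum_k\big(|PJ_km|^2-3\ip{J_kPm}{PJ_km}\big)-12\ep q^2 .
\end{align*}
\end{lemma}

\begin{pf}
The eigenvalue equation reads $\mathrm{tr}\,P=q+\Lambda$, which is the first
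identity. Work at a point where the $J_k$ are parallel, with an orthonormal
basis $v_i$. Commuting derivatives, we get
\begin{align*}
\sum_i(\nabla_{v_i}P)(v_i,m)&=\ip{\nabla q}{m}+q,\\
\sum_i(\nabla_{v_i}P)(J_kv_i,J_km)
&=-\tfrac12\sum_i\ip{R(v_i,J_kv_i)m}{J_km}=-4n\ep q,
\end{align*}
and, since quaternionic lines have curvature $-4\ep$,
$$(\nabla_mP)(J_km,J_km)-(\nabla_{J_km}P)(m,J_km)=-4\ep q^2 .$$
The first of these formulas gives $\mathcal D(Pm)$. The second gives
$$\mathcal D(Sm-Pm)=-12n\ep q-\mathrm{tr}\big(P(S-P)\big)+2\varphi ,$$
and $\mathrm{tr}(PS)=\frac14|S|^2$. For $\mathcal DW$, use the third formula and
$\mathcal D(J_km)=0$.
\end{pf}

The identity for $Sm$ is a form of Corlette's Bochner formula \cite{C2}. Where
$q\neq0$, let $\hat m=m/|m|$ and
\begin{gather*}
p_0=P\hat m,\qquad p_k=J_k^{-1}PJ_k\hat m,\qquad
\bar p=\tfrac13(p_1+p_2+p_3),\\
a=\ip{p_0}{\hat m},\qquad b=\ip{\bar p}{\hat m}.
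\end{gather*}
By analyticity, these are defined almost everywhere. We have $\varphi=3bq$ and
$\sum_{k=1}^3|p_k|^2\geq3|\bar p|^2\geq3b^2$. Since $S$ commutes with the $J_k$,
we also have $\frac14|S|^2\geq|S\hat m|^2=|p_0+3\bar p|^2$.

\subsection{Room for doubling}

The next proof is a divergence argument in the style of \cite{JL}.

\begin{Prop}\label{room}
$\kappa>\frac72$.
\end{Prop}

\begin{pf}
Otherwise $1\leq\Lambda\leq\frac72$. Put $y=q-\Lambda$. Where $q\neq0$, Lemma
\ref{identities} gives
\begin{align*}
q^{-1}\mathcal D(qSm)&\leq(6b-2+24\ep)q-|p_0+3\bar p|^2
-2\ip{p_0}{p_0+3\bar p},\\
q^{-1}\mathcal DW&\geq3\big(by+|\bar p|^2-3\ip{p_0}{\bar p}-4\ep q\big),\\
q^{-1}\mathcal D(qm)&=y-2a,\\
q^{-1}\mathcal D(qym)&=y^2-4ay-2\Lambda a .
\end{align*}
Let $c=(64+21\Lambda)/22$, $\beta=\frac3{32}\Lambda+\frac c2$, and
$$V=qSm-\tfrac83W+\beta qm-\tfrac3{32}qym .$$
In the resulting bound for $q^{-1}\mathcal DV$, the quadratic terms in
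$(p_0,\bar p)$ add up to $-3|p_0-2\bar p|^2-5|\bar p|^2$. Hence
$q^{-1}\mathcal DV-56\ep q$ is at most
\begin{multline*}
-3(a-2b)^2-5b^2+(6b-2)(y+\Lambda)-8by\\
+\beta(y-2a)-\tfrac3{32}(y^2-4ay-2\Lambda a).
\end{multline*}
Completing squares, this equals
$$-3\Big(a-2b-\frac y{16}+\frac c6\Big)^2
-5\Big(b+\frac y8-\frac{3\Lambda-c}5\Big)^2-\frac{y^2}{256}+R(\Lambda),$$
where $R(\Lambda)=\frac1{12}c^2+\frac15(3\Lambda-c)^2-2\Lambda$. The function
$R$ is convex, with $R(1)<-\frac12$ and
$R(\frac72)=\frac{625}{192}+\frac{289}{80}-7<-\frac18$. On the other hand,
$56\ep\leq0.014$, so
$$56\ep(y+\Lambda)-\frac{y^2}{256}\leq64(56\ep)^2+56\ep\Lambda<0.07 .$$
Thus $\mathcal DV<0$ almost everywhere, which contradicts
$\int\mathcal DV\,d\nu=0$.
\end{pf}

\subsection{A vector of charge 1}

\begin{Prop}\label{start}
$E_1<e(\kappa+2)$.
\end{Prop}

\begin{pf}
All integrals are taken against $\nu$. Integrating $\mathcal Dm$,
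$\mathcal D(Pm)$, $\mathcal D(qm)$ and $\mathcal D(Sm)$, we find
$$\int q=\int|P|^2=\Lambda,\quad\int q^2=\Lambda^2+2\int aq,\quad
3\int bq\geq(1-12\ep)\Lambda .$$
Since $\int a^2\leq\Lambda$, the Cauchy--Schwarz inequality gives
$\int q^2\leq\Lambda(1+\sqrt{1+\Lambda})^2\leq11\Lambda$, and then
\begin{equation}\label{gain}
3\int b^2\geq\frac{(1-12\ep)^2}{33}\,\Lambda\geq0.03\,\Lambda .
\end{equation}

Let $v=\nabla\Phi$, so that $\nabla v=\Phi(m\otimes m-P)$. In $L^2(X)$, the above
identities give $\|v\|^2=\Lambda$ and $\|\nabla v\|^2=\Lambda^2+\Lambda$. Let
$\Pi$ be the orthogonal projection onto the quaternionic line spanned by $v$.
Split $\nabla v$ into its components along $v$, along the $J_kv$, and in
$\ker\Pi$. The first has squared norm $N_1=\|\nabla|v|\|^2$, and
$N_1\geq\Lambda^2$ because $\Lambda$ is the bottom of the spectrum. The second
has squared norm $\int\sum_{k=1}^3|p_k|^2\geq0.03\,\Lambda$, by (\ref{gain}). So
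the third has squared norm
$$N_2\leq\Lambda^2+0.97\,\Lambda-N_1 .$$

Let $\Pi_0=\Pi-\frac1n\mathrm{Id}$ and $Z=|v|\,\Pi_0/|\Pi_0|$. This is a
Lipschitz function of $v$. We have $|\Pi_0|^2=4(n-1)/n$ and
$|v|^2|\nabla\Pi|^2=8|(1-\Pi)\nabla v|^2$. Therefore $\|Z\|^2=\Lambda$ and
$$\|\nabla Z\|^2=N_1+\frac{2n}{n-1}N_2\leq(\Lambda+1.95)\,\|Z\|^2 .$$

Traceless symmetric endomorphisms of $\fp$ which commute with the $J_k$ form the
$K$-type $(e_1+e_2;0)$. The highest weight component of $Z$ is thus a function
on $\Gamma\bs G$ of charge $1$. By Schur orthogonality, its Rayleigh quotient,
computed with all directions in $\fp$, is that of $Z$. Returning to the original
metric,
$$E_1\leq\kappa(Q-\kappa)+1.95\,(4n+8).$$
Finally $e(\kappa+2)-\kappa(Q-\kappa)=8n-16-12\kappa\geq8n-64>1.95\,(4n+8)$.
\end{pf}

\section{Proof of Theorems \ref{manifold} and \ref{large}}\label{end}

Let $n\geq1000$. By Proposition \ref{room}, we have $\kappa>\frac72$ in all
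cases. In other words, $\delta(\Gamma)<d+\frac52$ for $d=4n-4$. So the assumption
on $\delta$ in Theorem \ref{higher} is automatic when $p=4$.

\medskip
\noindent\textbf{Proof of Theorem \ref{large}}. If $\delta(\Gamma)\geq4n-2$,
then $\frac72<\kappa\leq4$. Propositions \ref{start} and \ref{jump} give
$E_1\leq e(4)$. Theorem \ref{criterion} then provides a periodic quaternionic
hyperplane. Its stabilizer in $\Gamma$ is a uniform lattice in a conjugate of
$Sp(1)\times Sp(n-1,1)$. Conversely, such a lattice has critical exponent
$4n-2$. The last assertion is Theorem \ref{higher} with $p=4$.

\medskip
\noindent\textbf{Proof of Theorem \ref{manifold}}. The group $\Gamma$ is not a
lattice, since uniform lattices have virtual cohomological dimension $4n$. It
has a finite index subgroup which is an orientable Poincar\'e duality group of
dimension $4n-4$, hence has nonzero real homology in this degree. By Theorem
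\ref{higher}, this subgroup acts cocompactly on a quaternionic hyperplane. That
hyperplane is the convex hull of the limit set, so it is $\Gamma$-invariant.

\bigskip
\noindent 2020 {\sl Mathematics Subject Classification.} 22E40, 22E46, 53C24,
37A17.

\noindent{\sl Key words and phrases.} Quaternionic hyperbolic space, convex
cocompact group, critical exponent, rigidity, isolated representation.

\end{document}
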